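\documentclass[10pt]{article}
\usepackage{amsfonts,amssymb,amsmath,amsthm}

\theoremstyle{plain}
\newtheorem{assumption}{Assumption}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{examples}[theorem]{Examples}
\newtheorem{remark}[theorem]{Remark}

\renewcommand{\labelenumi}{(\roman{enumi})}
\newcommand{\R}{\mathbb R}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\HH}{\mathcal H}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\Capa}{\operatorname{Cap}}

\begin{document}
\title{A Necessary and Sufficient Condition for the\\ Scale-invariant Boundary Harnack Principle}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We characterize the domains that satisfy the scale-invariant boundary Harnack principle. They are the domains that become inner uniform when obstacles of small capacity are disregarded. No John condition and no capacity density condition is assumed. The result holds for every irreducible diffusion, symmetric or not, that satisfies the elliptic Harnack inequality on a doubling space. In Euclidean space it follows that a domain satisfies the principle for one uniformly elliptic divergence form operator if and only if it does so for all of them.
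\end{abstract}

\section*{Introduction}

When two positive harmonic functions vanish on a common piece of the boundary of a domain, one may ask whether they vanish at the same rate. Equip a domain $\Omega\subsetneq\R^n$ with a metric, with balls $B_*(x,r)$. The \emph{scale-invariant boundary Harnack principle} holds if there are $A\ge2$ and $R>0$ with the following property. For $x\in\Omega$, $r<R$, and any non-negative $u,v$ that are harmonic in $B_*(x,Ar)$ and vanish weakly on the adjacent part of $\partial\Omega$,
\begin{equation}\label{eq:BHP}
u(y)v(y')\le A\,u(y')v(y),\qquad\forall y,y'\in B_*(x,r).\tag{BHP}
\end{equation}
Three metrics are in use:
\begin{enumerate}
\item the Euclidean distance;
\item the \emph{inner diameter metric} $\rho(x,y)$, the infimum of the diameters of the curves joining $x$ to $y$ in $\Omega$;
\item the \emph{inner length metric} $d_\Omega(x,y)$, the infimum of their lengths.
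\end{enumerate}

Ancona \cite{Anc78} and Wu \cite{Wu78} obtained the principle on Lipschitz domains, Aikawa \cite{Aik01} on uniform domains, and Aikawa, Lundh and Mizutani \cite{ALM03} on inner uniform domains; see also \cite{Anc07}. Write $\delta(z)$ for the distance from $z$ to the complement of $\Omega$. A Euclidean domain is inner uniform if any two points $x,y$ are joined by a curve $\gamma$ with
\begin{equation}\label{eq:classical}
\diam\gamma\le C\rho(x,y),\qquad \delta(z)\ge C^{-1}\min\{|z-x|,|z-y|\}\quad\forall z\in\gamma .
\end{equation}
This form of the condition comes from \cite{BV96}. It is equivalent to the one with lengths \cite{Vai98}.

Gyrya and Saloff-Coste \cite{GSC11} treated inner uniform domains in symmetric Dirichlet spaces with volume doubling and a Poincar\'e inequality. Lierl and Saloff-Coste \cite[Theorem 4.2]{LSC} allowed non-symmetric forms whose lower order and skew-symmetric parts are suitably controlled. For symmetric forms the elliptic Harnack inequality suffices, by Barlow and Murugan \cite{BM19} and A.~Chen \cite{Che24}. Recently, Hara proved the principle on uniform domains for abstract classes of supersolutions satisfying measure-theoretic growth axioms \cite{Har26a}, and for $p$-harmonic functions \cite{Har26b}.

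Less is known about the converse. Aikawa \cite{Aik04} showed that the principle characterizes (inner) uniformity among \emph{John domains that satisfy the capacity density condition}. The same two restrictions appear in \cite[Theorem 10]{Har26b}. Uniformity is not necessary in general, even up to polar sets \cite[Section 7]{Har26b}.

We give a condition that is necessary and sufficient for an arbitrary domain. Keep the first half of \eqref{eq:classical}. In the second half, instead of asking that a ball around $z$ lie in $\Omega$, ask that the diffusion started at $z$ have a definite chance of leaving that ball before it leaves $\Omega$. Our main result, Theorem \ref{thm:main}, says that this is equivalent to the boundary Harnack principle. The only quantitative hypotheses are metric doubling and the elliptic Harnack inequality. No Dirichlet form, dual process, reference measure or Green function is used. The sufficiency half therefore extends the theorem of \cite{LSC} both to more operators and to more domains, and the class of domains cannot be enlarged further. The method is linear, and says nothing about the nonlinear equations of \cite{Har26a,Har26b}.

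In Euclidean space the condition can be expressed through the capacity density
\[
\kappa(z,t)=t^{2-n}\Capa\big(\bar B(z,t)\setminus\Omega,\,B(z,2t)\big),
\]
where $\Capa(E,B)=\inf\{\int|\nabla f|^2: f\in C_c^\infty(B),\ f\ge1\text{ on }E\}$.

\begin{theorem}\label{thm:euclid}
Let $L=\operatorname{div}(a\nabla)$ on $\R^n$, $n\ge2$, where $a$ is bounded, measurable, uniformly elliptic and not necessarily symmetric. There is $\eta_*>0$, depending only on $n$ and the bounds on $a$, such that for every domain $\Omega\subsetneq\R^n$ the following are equivalent.
\begin{enumerate}
\item The scale-invariant boundary Harnack principle holds for $L$ in the metric $d_\Omega$.
\item It holds for $L$ in the metric $\rho$.
\item There are $C\ge1$ and $R>0$ such that any $x,y\in\Omega$ with $\rho(x,y)<R$ are joined by a curve $\gamma$ in $\Omega$ with $\diam\gamma\le C\rho(x,y)$ and
\[
\kappa\big(z,\,C^{-1}\min\{|z-x|,|z-y|\}\big)\le\eta_*\qquad\forall z\in\gamma\setminus\{x,y\}.
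\]
\item For every $\eta>0$, condition \emph{(iii)} holds with $\eta$ in place of $\eta_*$.
\end{enumerate}
The principle in the Euclidean metric is characterized in the same way, with $|x-y|$ in place of $\rho(x,y)$. In particular, the validity of each version is independent of $L$.
\end{theorem}

Corollary \ref{cor:inner} draws two more consequences. The John hypothesis in Aikawa's converse is superfluous. Also, a bounded Euclidean domain satisfies the principle for \emph{all} diffusions in our class exactly when it is inner uniform.

The last step of the sufficiency proof uses known tools. These are the box argument of Bass and Burdzy \cite{BB91}, in Aikawa's form \cite{Aik01}, and a growth lemma proof of the Carleson estimate in the spirit of Safonov \cite{Saf20} and De Silva and Savin \cite{DS}. Harnack inequalities outside sets of small capacity also occur in \cite{DS}. The main new arguments are a self-improvement property of the survival condition (Proposition \ref{prop:improve}) and the proof of necessity (Section \ref{ssec:nec}).

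Section \ref{sec:prelim} describes the setting and derives a weak Harnack inequality. Section \ref{sec:survival} contains the estimates for survival probabilities. The main theorem is stated and proved in Section \ref{sec:BHP}, and Section \ref{sec:euclid} treats Euclidean domains.

\section{Preliminaries}\label{sec:prelim}

\subsection{Diffusions and harmonic functions}

Let $(X,d)$ be a locally compact, locally connected, separable metric space. Its connected open subsets are path connected. Open and closed balls are written $B(x,r)$ and $\bar B(x,r)$. Let $(Z_s,\PP_x)$ be a strong Markov process on $X$ with continuous paths. Set
\[
T_E=\inf\{s\ge0:Z_s\in E\},\qquad\tau_U=T_{X\setminus U},\qquad\tau(x,r)=\tau_{B(x,r)}.
\]
A bounded Borel function $u$ is \emph{harmonic} in an open set $U$ if $u(x)=\EE_xu(Z_{\tau_V})$ for all open $V\Subset U$ and $x\in V$. A Borel function $g:X\to[0,1]$ is \emph{superharmonic} in $U$ if $\EE_xg(Z_\sigma)\le g(x)$ for all $x\in U$ and all stopping times $\sigma\le\tau_U$. For closed $E$, the function $x\mapsto\PP_x(T_E\le\tau_U)$ is superharmonic in $U$ and harmonic in $U\setminus E$.

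Fix an open set $Y\subset X$ and $R_0\in(0,\infty]$. A ball is \emph{admissible} if it lies in $Y$ and has radius less than $R_0$. Only the process stopped at $\tau_Y$ will matter.

\begin{assumption}\label{as}
There are constants $K_0,H_0\ge2$ and $(N_\epsilon)_{0<\epsilon<1}$ such that every admissible ball $B=B(x,r)$ has the following properties.
\begin{enumerate}
\item \emph{(Doubling)} $B$ is relatively compact and can be covered by $N_\epsilon$ balls of radius $\epsilon r$.
\item \emph{(Irreducibility)} $\tau_B<\infty$ almost surely. If $U\subset B$ is open and connected, the process started at any point of $U$ visits any given non-empty open subset of $U$ before $\tau_U$ with positive probability.
\item \emph{(Elliptic Harnack inequality)} If $u\ge0$ is harmonic in $B$, then
\begin{equation}\label{eq:EHI}
\sup_{B(x,r/K_0)}u\le H_0\inf_{B(x,r/K_0)}u.\tag{EHI}
\end{equation}
\end{enumerate}
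\end{assumption}

This assumption is in force throughout, and all constants may depend on $K_0$, $H_0$, $(N_\epsilon)$. Balls that occur in lemmas and their proofs are understood to be admissible.

By the usual oscillation argument, harmonic functions are continuous. A non-negative harmonic function on a connected open set is positive or identically zero. The indicator of a component of $B(x,r)$ is harmonic in $B(x,r)$, so
\begin{equation}\label{eq:conn}
B(x,r/K_0)\text{ lies in a single component of }B(x,r).
\end{equation}

\begin{examples}\label{ex}
\begin{enumerate}
\item Assumption \ref{as} holds with $Y=\R^n$ and $R_0=\infty$ for the diffusion generated by the operator of Theorem \ref{thm:euclid}; see \cite{Aro68}.
\item Let $a$ be symmetric, bounded, Borel and uniformly elliptic. There is a strong Markov family of solutions of the martingale problem for $\sum a_{ij}\partial_i\partial_j$ \cite{Kry73}. It satisfies Assumption \ref{as} by the Krylov--Safonov estimates and the support theorem; see \cite{Bas98}.
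\item The forms of \cite{LSC} satisfy a Harnack inequality and lower bounds for Dirichlet heat kernels \cite[Theorems 2.8 and 3.10]{LSC}, but may have a killing part. In a ball where these estimates hold, take the Doob transform by a positive weak solution $h$ on a larger ball. This removes the killing and replaces each solution $u$ by $u/h$. It at most squares the Harnack constant, and it does not affect \eqref{eq:BHP}. The transformed process satisfies Assumption \ref{as}.
\item The symmetric forms of \cite{BM19,Che24} have two-sided heat kernel bounds after a time change and a quasisymmetric change of metric \cite{BCM}. So they too give a diffusion that satisfies Assumption \ref{as} and has the same harmonic functions.
\end{enumerate}
\end{examples}

\subsection{Weak Harnack inequality}

Lower bounds for hitting probabilities are usually drawn from Green function estimates. The next lemma obtains them from Assumption \ref{as} alone.

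\begin{lemma}\label{lem:WH}
There are $K\ge4$ and, for $0<\epsilon\le1$, constants $H(\epsilon)\ge1$ with the following property. If $d(y,z)\le r$, $\epsilon r\le t\le r$, and $g$ is superharmonic in $B(y,Kr)$, then
\begin{equation}\label{eq:WH}
\EE_z\,g(Z_{\tau(z,t)})\le H(\epsilon)g(y).
\end{equation}
In particular, for every closed set $E$,
\begin{equation}\label{eq:hit}
\PP_y\big(T_E\le\tau(y,Kr)\big)\ge H(\epsilon)^{-1}\,\PP_z(Z_{\tau(z,t)}\in E).
\end{equation}
\end{lemma}

\begin{proof}
We first find $K'\ge3$ and $c>0$ such that
\begin{equation}\label{eq:ball}
\PP_y\big(T_{\bar B(z,t)}<\tau(z,K't)\big)\ge c\qquad\text{if }d(y,z)\le2t .
\end{equation}
We may suppose $d(y,z)>t$. Cover $S=\{w:d(z,w)=t\}$ by a bounded number $N$ of balls of radius $t/(4K_0)$ centered on $S$. For $R\ge3K_0t$, let $O_R$ be the component of $y$ in $B(z,R)\setminus\bar B(z,t/2)$. By \eqref{eq:conn}, each of the $N$ balls is contained in $O_R$ or disjoint from it. As $O_R$ increases with $R$, there is $R=2^k\cdot3K_0t$, $0\le k\le N$, with $O_R\cap S=O_{2R}\cap S$.

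Let $f(w)=\PP_w(T_{\bar B(z,t/4)}<\tau(z,2R))$. Irreducibility and \eqref{eq:conn} give $f(y)>0$. The function $f$ is harmonic in $B(w,t/4)$ for every $w\in O_R$. Since $O_R$ is connected, doubling and \eqref{eq:EHI} give $f\le Cf(y)$ on $O_R$. If the process from $y$ reaches $S$ before $\tau(z,2R)$, it first does so at a point of $O_{2R}\cap S\subset O_R$. Therefore
\[
f(y)\le\PP_y\big(T_S<\tau(z,2R)\big)\cdot Cf(y),
\]
which proves \eqref{eq:ball}.

Now let $y,z,r,t,g$ be as in the lemma, with $K=K'+1$. By iterating \eqref{eq:ball}, the process from $y$ enters $\bar B(z,t/(2K_0))$ before $\tau(y,Kr)$ with probability at least $c(\epsilon)>0$. The function $\bar g(w)=\EE_wg(Z_{\tau(z,t)})$ is harmonic in $B(z,t)$, so $g\ge\bar g\ge\bar g(z)/H_0$ on $\bar B(z,t/(2K_0))$. Hence $g(y)\ge c(\epsilon)\bar g(z)/H_0$.
\end{proof}

\section{Survival estimates and inner uniformity}\label{sec:survival}

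\subsection{Inner metrics}

Let $\Omega\subsetneq X$ be open and connected. Put $F=X\setminus\Omega$, $T=T_F$ and $\delta(x)=d(x,F)$. For $x\in\Omega$, let $D(x,r)$ be the component of $x$ in $\Omega\cap B(x,r)$. Let $\rho$ be the inner diameter metric. We use the following inclusions freely:
\begin{gather*}
B_\rho(x,r)\subset D(x,r)\subset B_\rho(x,2r),\qquad
\Omega\cap\overline{D(x,r)}\subset D(x,r')\ \text{ if }r'>r,\\
D(y,s)\subset D(x,r+s)\ \text{ if }y\in D(x,r).
\end{gather*}
The next notion lets us treat $\rho$ and $d_\Omega$ together.

\begin{definition}
A metric $d_*\ge\rho$ on $\Omega$, with balls $B_*(x,r)$, is \emph{tame} if it induces the topology of $\Omega$ and for each $\theta\in(0,1)$ there is $\Lambda_\theta\ge1$ such that
\begin{equation}\label{eq:tame}
\PP_y\big(Z_s\in B_*(y,\Lambda_\theta t)\text{ whenever }s\le\tau(y,t)\text{ and }s<T\big)\ge1-\theta
\end{equation}
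for all admissible balls $B(y,t)$ with $y\in\Omega$.
\end{definition}

The metric $\rho$ is always tame, with $\Lambda_\theta=3$. In the setting of Theorem \ref{thm:euclid}, so is $d_\Omega$ (Lemma \ref{lem:tame}). We fix a tame metric $d_*$, and constants may depend on $(\Lambda_\theta)$. Note that $B_*(x,r)\subset D(x,r)$. A set is \emph{$t$-separated} if its points are at mutual $d_*$-distance at least $t$.

\subsection{Uniformity up to small capacity}

For $t>0$ and $\eta\in(0,1)$, set
\[
q(z,t)=\PP_z\big(T\le\tau(z,t)\big),\qquad G(\eta,t)=\{z\in\Omega:q(z,t)\le\eta\}.
\]
The set $G(\eta,t)$ increases with $\eta$, decreases with $t$, and contains $\{\delta>t\}$. For a ball $B$ we also write $q_B(z)=\PP_z(T\le\tau_B)$. This function is superharmonic in $B$, harmonic in $\Omega\cap B$ and equal to $1$ on $F$. Moreover $q(z,t)\le q_B(z)$ if $B(z,t)\subset B$.

\begin{definition}
Let $\eta\in(0,1)$ and $C\ge1$. A curve $\gamma$ from $x$ to $y$ in $\Omega$ is \emph{$(\eta,C)$-uniform} if $\diam\gamma\le C\rho(x,y)$ and
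\[
q\big(z,\,C^{-1}\min\{d(z,x),d(z,y)\}\big)\le\eta\qquad\forall z\in\gamma\setminus\{x,y\}.
\]
\end{definition}

Part (ii) of the next lemma replaces the volume counting of \cite{Vai98} and \cite[Lemma 3.8]{LSC}.

\begin{lemma}\label{lem:count}
Let $\theta,\eta\in(0,1)$ and $M\ge1$.
\begin{enumerate}
\item There is $c=c(\theta,\eta)>0$ such that $B_*(z,t)$ meets $G(\eta,ct)$ whenever $z\in G(1-\theta,t)$.
\item A $t$-separated subset of $G(1-\theta,t)\cap B(x,Mt)$ has at most $N(\theta,M)$ points.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $t'=t/(2\Lambda_{\theta/2})$. For $z\in G(1-\theta,t)$, \eqref{eq:tame} gives
\begin{equation}\label{eq:stay}
\PP_z\big(Z_s\in B_*(z,t/2)\text{ for all }s\le\tau(z,t')\big)\ge\theta/2 .
\end{equation}
(i) Choose $n$ with $(1-\eta)^n<\theta/2$. By time $\tau(z,t')$ the process has completed $n$ successive displacements of length $t'/n$. If $B_*(z,t)$ missed $G(\eta,t'/n)$, the strong Markov property would bound the probability in \eqref{eq:stay} by $(1-\eta)^n$.

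(ii) Cover $B(x,Mt)$ by boundedly many balls $B(w,t'/(2K_0))$. If a point $z$ of our set lies in such a ball, then $B(w,t'/2)\subset B(z,t')$. So \eqref{eq:stay} and \eqref{eq:EHI} give
\[
\PP_w\big(Z_{\tau(w,t'/2)}\in B_*(z,t/2)\big)\ge\theta/(2H_0).
\]
For different $z$ these events are disjoint. Hence the ball contains at most $2H_0/\theta$ points of the set.
\end{proof}

\begin{lemma}\label{lem:link}
Let $c_0=1/(H_0+2)$, $K_1=5K_0+6$ and $\eta\in(0,1)$. Any $p,p'\in G(c_0\eta,K_1t)$ with $d(p,p')\le4t$ are joined by a curve in $G(\eta,t)\cap B(p,K_1t)$.
\end{lemma}

\begin{proof}
Let $B_j=B(p,(5K_0+j)t)$ and $g=q_{B_2}$. Then $g(p),g(p')\le c_0\eta$. The set $O=\{w\in B_1:g(w)<\eta\}$ is open and contained in $G(\eta,t)$. Since $g$ is superharmonic, $\PP_y(\tau_O\le\tau_{B_0})\le g(y)/\eta\le c_0$ for $y=p,p'$. Let $V$ be the component of $p$ in $O$. If $p'\notin V$, then \eqref{eq:EHI} gives
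\[
1-c_0\le\PP_p(Z_{\tau_{B_0}}\in V)\le H_0\,\PP_{p'}(Z_{\tau_{B_0}}\in V)\le H_0c_0,
\]
which is false.
\end{proof}

\subsection{Self-improvement}

We show that a curve along which survival is possible can be replaced by one along which survival is very likely, at a smaller scale. Put $K_2=2K+K_1+3$.

\begin{lemma}\label{lem:path}
For $\theta,\eta\in(0,1)$ there is $\epsilon>0$ with the following property. For each $z\in G(1-\theta,t)$ there is $\ell\in[\epsilon t,t/K_2]$ such that
\[
\PP_z\Big(d\big(Z_s,G(\eta,K_2\ell)\big)<\ell\ \text{ for all }s\le\tau(z,t/2)\Big)\ge\theta/2 .
\]
\end{lemma}

\begin{proof}
Let $K'=3KK_2$. For $j\ge1$ let $\ell_j=(4K')^{-j}t$, and define the closed set
\[
W_j=\{w:d(w,G(\eta,K_2\ell_j))\ge\ell_j\}.
\]
Let $f=1-q_{B(z,t)}$, so that $f(z)\ge\theta$.

\emph{Step 1: a point where $f$ is not small is close to few of the $W_j$.} Suppose $d(y,W_j)\le2K_2\ell_j$, and pick $w\in W_j$ with $d(y,w)\le3K_2\ell_j$. The ball $\bar B(w,\ell_j/2)$ misses $G(\eta,K_2\ell_j)$, so $q_{B(y,K'\ell_j)}>\eta$ on it. By \eqref{eq:WH},
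\begin{equation}\label{eq:hazard}
q(y,K'\ell_j)\ge a:=\eta/H\big(1/(6K_2)\big).
\end{equation}
Now let $y\in\bar B(z,t/2)$ satisfy $d(y,W_j)\le K_2\ell_j$ for $m$ different indices $j$. For each of them, apply \eqref{eq:hazard} at the point $Z_{\tau(y,K_2\ell_j)}$. Given its past, the process from $y$ meets $F$ during $[\tau(y,K_2\ell_j),\tau(y,2K'\ell_j)]$ with probability at least $a$. These time intervals are disjoint and end by $\tau(z,t)$. Hence $f(y)\le(1-a)^m$. Fix $m$ with $(1-a)^m\le\theta/4$.

\emph{Step 2: choice of the scale.} Let $\tau=\tau(z,t/2)$, and let $\sigma\le T$ be the exit time from the open set $\{y\in B(z,t):f(y)>\theta/4\}$. From $f(z)=\EE_zf(Z_{\sigma\wedge\tau})$ we get
\begin{equation}\label{eq:34}
\PP_z(\tau<\sigma)\ge3\theta/4 .
\end{equation}
Let $S_j=T_{W_j}$, and let $S_j'$ be the first later time at which the process is at distance $K_2\ell_j$ from $Z_{S_j}$. Put $\Gamma_j=\{S_j\le\tau,\ S_j<\sigma\}$. Since $q(\cdot,K_2\ell_j)>\eta$ on $W_j$ and $\sigma\le T$, the strong Markov property gives
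\[
\eta\,\PP_z(\Gamma_j)\le\PP_z\big(\Gamma_j\cap\{\sigma\le S_j'\}\big).
\]
No path belongs to $m$ of the events on the right. Otherwise, let $S$ be the largest of the $m$ corresponding times $S_j$. Then $S_j\le S<\sigma\le S_j'$ for each of these $j$. So $Z_S\in\bar B(z,t/2)$ is within $K_2\ell_j$ of each of these $W_j$, while $f(Z_S)>\theta/4$. This contradicts Step 1.

It follows that $\sum_j\PP_z(\Gamma_j)\le m/\eta$. Thus $\PP_z(\Gamma_j)\le\theta/4$ for some $j\le\lceil4m/(\eta\theta)\rceil$. By \eqref{eq:34}, $\PP_z(S_j>\tau)\ge\theta/2$, and we take $\ell=\ell_j$.
\end{proof}

\begin{proposition}\label{prop:improve}
For $\theta,\eta\in(0,1)$ there is $\epsilon>0$ with the following property. Let $\gamma$ be a curve in $G(1-\theta,t)$ whose endpoints lie in $G(c_0\eta,t)$. Then the endpoints are joined by a curve in $G(\eta,\epsilon t)$ that stays within distance $t$ of $\gamma$.
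\end{proposition}

\begin{proof}
Apply Lemma \ref{lem:path} with $\eta'=c_0\eta\theta/(4H(1/2))$ in place of $\eta$. This gives $\epsilon$ and, for each $z\in\gamma$, a scale $\ell(z)$. Taking $s=0$ in that lemma, we also find
\[
p(z)\in G(\eta',K_2\ell(z))\cap B(z,\ell(z)).
\]
Write $y\sim y'$ if $y$ and $y'$ are joined by a curve of the required kind. By Lemma \ref{lem:link}, $z\sim p(z)$ for each endpoint $z$. It remains to show that $p(z)\sim p(z')$ when $z,z'\in\gamma$ and $d(z,z')\le\epsilon t$.

We may suppose that $\ell=\ell(z)\ge\ell'=\ell(z')$. Put $p=p(z)$ and $g=q_{B(p,K_2\ell)}$. Then $d(p,z')\le2\ell$ and $g(p)\le\eta'$. By \eqref{eq:WH} and Markov's inequality,
\[
\PP_{z'}\big(g(Z_{\tau(z',\ell)})>c_0\eta\big)\le\theta/4 .
\]
Compare this with Lemma \ref{lem:path} at $z'$. There must be a path in $\bar B(z',\ell)$, from $z'$ to a point $w$ with $g(w)\le c_0\eta$, that stays within $\ell'$ of $G(\eta',K_2\ell')$.

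Since $d(p,w)\le3\ell$, we have $w\in G(c_0\eta,K_1\ell)$. Lemma \ref{lem:link} at scale $\ell$ gives $p\sim w$. Sampling the path finely, we obtain points $p(z')=p_0,p_1,\dots,p_k=w$ of $G(c_0\eta,K_1\ell')$, each within $\ell'$ of the path, with $d(p_i,p_{i+1})\le3\ell'$. Lemma \ref{lem:link} at scale $\ell'$ gives $p(z')\sim w$. All curves used stay within $(K_1+2)\ell\le t$ of $z'$.
\end{proof}

\section{Boundary Harnack principle}\label{sec:BHP}

\subsection{Reduction to reference points}

Let $U\subset\Omega$ be an open subset of an admissible ball. Denote by $\HH(U)$ the set of functions
\[
u(x)=\EE_x\phi(Z_{\tau_U}),\qquad\phi\ge0\text{ bounded and Borel},\quad\phi=0\text{ on }F .
\]
Such a function vanishes on $F$ and satisfies $u(x)=\EE_xu(Z_\sigma)$ for all stopping times $\sigma\le\tau_U$. In particular $\HH(U)\subset\HH(V)$ for open $V\subset U$. For $A\ge2$, we say that $\mathrm{BHP}(x,r;A)$ holds if \eqref{eq:BHP} holds for all $u,v\in\HH(B_*(x,Ar))$.

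\begin{theorem}\label{thm:main}
Suppose that Assumption \ref{as} holds with $Y=X$. Let $\Omega\subsetneq X$ be any domain, equipped with $\rho$ or with another tame metric. The following are equivalent.
\begin{enumerate}
\item[(a)] There are $A$ and $R>0$ such that $\mathrm{BHP}(x,r;A)$ holds for all $x\in\Omega$ and $r<R$.
\item[(b)] For some $\eta\in(0,1)$ there are $C$ and $R>0$ such that any $x,y\in\Omega$ with $\rho(x,y)<R$ are joined by an $(\eta,C)$-uniform curve.
\item[(c)] The same is true for every $\eta\in(0,1)$.
\end{enumerate}
If $R_0=\infty$ and $\Omega$ is unbounded, the three statements with $R=\infty$ are also equivalent.
\end{theorem}

This is an immediate consequence of the following local and quantitative statement, in which $Y$ is arbitrary.

\begin{theorem}\label{thm:local}
Let $x_0\in\Omega$ and $r>0$.
\begin{enumerate}
\item For $\theta\in(0,1)$ and $C_u\ge1$ there is $A=A(\theta,C_u)$ with the following property. Suppose that $B(x_0,Ar)$ is admissible and does not contain $\Omega$, and that any two points of $D(x_0,Ar)$ are joined by a $(1-\theta,C_u)$-uniform curve. Then $\mathrm{BHP}(x_0,r;A)$ holds.
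\item For $A\ge2$ and $\eta\in(0,1)$ there is $C_*=C_*(A,\eta)$ with the following property. Suppose that $B(x_0,C_*r)$ is admissible and does not contain $\Omega$, and that $\mathrm{BHP}(x,t;A)$ holds whenever $t\le C_*r$ and $B_*(x,At)\subset D(x_0,C_*r)$. Then any two points of $D(x_0,r)$ are joined by an $(\eta,C_*)$-uniform curve.
\end{enumerate}
\end{theorem}

\begin{remark}\label{rem}
\begin{enumerate}
\item $\mathrm{BHP}(x,r;A)$ is an inequality between harmonic measures. It is enough to test it on a dense class of $\phi\in C_c(\Omega)$, and it extends to unbounded $\phi\ge0$. For a Dirichlet form, a weak solution that vanishes weakly on $\partial\Omega$ is, on any smaller inner ball, the harmonic extension of its quasi-continuous version. So the formulation with weak solutions is equivalent to ours, up to the value of $A$.

For $\rho$, and for $d_\Omega$ in a geodesic space, it also makes no difference whether the centers lie in $\Omega$ or on the boundary of its completion. Indeed, either $B(x,K_0r)\subset\Omega$ and \eqref{eq:EHI} applies, or a boundary point lies at inner distance $O(r)$ from $x$.

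\item On an inner uniform domain in the sense of \cite{LSC}, the metrics $\rho$ and $d_\Omega$ are comparable \cite[Lemma 3.8]{LSC}. Hence inner uniform curves are $(\eta,C)$-uniform for every $\eta$. With Examples \ref{ex}(iii), Theorem \ref{thm:local}(i) gives the conclusion of \cite[Theorem 4.2]{LSC} on such domains, though without an explicit dilation factor. The constants depend on the form only through its elliptic Harnack constant. The sector constant and the Dirichlet eigenvalues that enter there are not needed.

\item Suppose that (a) holds for the ambient balls $\Omega\cap B(x,r)$. For small $r$, test it with the indicators of $D(x,2Ar)$ and of $\Omega$ as boundary data. The first solution is positive at $x$ and vanishes off $D(x,2Ar)$. The second is positive throughout $\Omega\cap B(x,Ar)$. Hence $\Omega\cap B(x,r)\subset D(x,2Ar)$. So the ambient version of (a) is equivalent to (a) for $\rho$ together with the bound $\rho(x,y)\le Cd(x,y)$ for small $d(x,y)$.
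\end{enumerate}
\end{remark}

In the proof of Theorem \ref{thm:local}, every ball has radius at most $C'r$ and lies in $B(x_0,C'r)$. Here $C'$ depends only on $(\theta,C_u)$ in (i), and only on $(A,\eta)$ in (ii). The constant in the conclusion is chosen last, so that all these balls are admissible. Both implications pass through the following notion.

\begin{definition}
An \emph{$(\eta,C)$-system of reference points over $(x_0,R)$} is a family of points $p(x,t)\in D(x,t)$, for $x\in D(x_0,R)$ and $0<t\le R$, with two properties.
\begin{enumerate}
\item For each $x$, $p(x,t)=x$ when $t$ is small enough.
\item If $x'\in D(x,t)\cap D(x_0,R)$ and $t/2\le t'\le t$, then $p(x,t)$ and $p(x',t')$ are joined by a curve in $G(\eta,t/C)\cap B(x,Ct)$.
\end{enumerate}
\end{definition}

\begin{proposition}\label{prop:A}
Suppose that $\Omega\not\subset B(x_0,3R)$ and that any two points of $D(x_0,3R)$ are joined by a $(1-\theta,C_u)$-uniform curve. Then for each $\eta\in(0,1)$ there is an $(\eta,C)$-system over $(x_0,R)$, with $C=C(\theta,C_u,\eta)$.
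\end{proposition}

\begin{proposition}\label{prop:B}
There is $\eta_0\in(0,1)$, and for each $C\ge1$ there is $A_0\ge4$, with the following property. If an $(\eta_0,C)$-system over $(x_0,4r)$ exists, then $u(y)v(y')\le A_0u(y')v(y)$ for all $u,v\in\HH(D(x_0,A_0r))$ and $y,y'\in D(x_0,r)$.
\end{proposition}

\begin{proposition}\label{prop:C}
Assume the hypotheses of Theorem \ref{thm:local}\emph{(ii)}, with $C_*$ large enough in terms of $A$ and $\eta$. Then there is an $(\eta,C)$-system over $(x_0,8r)$, with $C=C(A,\eta)$.
\end{proposition}

\begin{proof}[Proof of Theorem \ref{thm:local}]
Consider an $(\eta,C)$-system over $(x_0,R)$. Let $x,y\in D(x_0,R)$ with $y\in D(x,t)$ and $t\le R$. For large $k$, join consecutive points of the sequence
\[
x=p(x,2^{-k}t),\ \dots,\ p(x,t/2),\ p(x,t),\ p(y,t),\ p(y,t/2),\ \dots,\ p(y,2^{-k}t)=y .
\]
A piece at scale $s=2^{-j}t$ lies in $G(\eta,s/C)$, and in $B(x,Cs)$ or $B(y,Cs)$. We use this curve in two ways.

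First, let $x\neq y$ lie in $D(x_0,R/8)$ and take $t=2\rho(x,y)$. The curve is then $(\eta,6C^2)$-uniform. With Proposition \ref{prop:C}, this proves (ii).

Second, a connected set of $d_*$-diameter greater than $Ns$ contains an $s$-separated set of $N+1$ points. By Lemma \ref{lem:count}(ii), a piece at scale $s$ therefore has $d_*$-diameter $O(s)$. Taking $x=x_0$ and $t=R$, and summing over the scales, we get
\[
D(x_0,R)\subset B_*(x_0,C''R),\qquad C''=C''(\eta,C).
\]
To prove (i), let $C=C(\theta,C_u,\eta_0)$ be given by Proposition \ref{prop:A}, let $A_0$ be given by Proposition \ref{prop:B}, and take $R=A_0r$. If $A\ge C''A_0$, then $\HH(B_*(x_0,Ar))\subset\HH(D(x_0,A_0r))$. Since $B_*(x_0,r)\subset D(x_0,r)$, Proposition \ref{prop:B} gives $\mathrm{BHP}(x_0,r;A)$.
\end{proof}

\subsection{Proof of Proposition \ref{prop:A}}

Let $\eta'=\min\{c_0\eta,\ \theta/(2H(1/C_u))\}$. Let $x\in D(x_0,R)$ and $t\le R$. Since $\Omega$ is connected and not contained in $B(x,t)$, there is $y\in\Omega\cap\overline{D(x,t)}$ with $d(x,y)=t$. On a uniform curve from $x$ to $y$, take the first point $z$ with $d(x,z)=t/4$. Then $z\in D(x,t/2)\cap G(1-\theta,t/(4C_u))$. Lemma \ref{lem:count}(i) gives a constant $c\in(0,1/2)$ and a point
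\[
p(x,t)\in D(x,t)\cap G(\eta',2ct).
\]
When $t<\delta(x)$ we choose $p(x,t)=x$.

Let $p=p(x,t)$ and $p'=p(x',t')$, where $x'\in D(x,t)$ and $t/2\le t'\le t$. Both points lie in $D(x,2t)\cap G(\eta',ct)$. A uniform curve $\gamma$ between them has diameter at most $4C_ut$. We claim that
\begin{equation}\label{eq:claimA}
\gamma\subset G\big(1-\theta/2,\ ct/(KC_u)\big).
\end{equation}
This is clear at $p$ and $p'$. For any other $z\in\gamma$, we may suppose by symmetry that $\ell=d(z,p)\le d(z,p')$. Then $q(z,\ell/C_u)\le1-\theta$, which is enough if $\ell\ge ct/K$. If $\ell<ct/K$, let $g=q_{B(p,ct)}$. The strong Markov property and \eqref{eq:WH} give
\begin{align*}
q(z,ct/2)\le g(z)&\le q(z,\ell/C_u)+\EE_zg(Z_{\tau(z,\ell/C_u)})\\
&\le1-\theta+H(1/C_u)\eta'\le1-\theta/2 .
\end{align*}
This proves \eqref{eq:claimA}. Proposition \ref{prop:improve}, at scale $ct/(KC_u)$, now gives the required curve from $p$ to $p'$.\qed

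\subsection{Proof of Proposition \ref{prop:B}}

Let $U=D(x_0,A_0r)$ and $U'=D(x_0,A_0r/2)$. We take $A_0$ so large, in terms of $C$, that all curves and all sets $D(\cdot,\cdot)$ used below lie in $U'$. Let $u\in\HH(U)$. We may assume that $u>0$ on $U$. Set
\[
\omega(y)=\PP_y\big(\tau(x_0,2r)<T\big).
\]
It suffices to find a number $\mu_0>0$, depending on $u$, such that $u/(\mu_0\omega)$ is bounded above and below on $D(x_0,r)$ by positive constants depending only on $C$.

The values of $u$ along a curve in $G(\eta,t)$ cannot be compared by \eqref{eq:EHI}, because $F$ may come arbitrarily close to the curve. We compare medians instead. Let $\lambda(p,t)$ be the largest median of $u(Z_{\tau_{D(p,t)}})$ under $\PP_p$. Define the closed sets
\begin{align*}
E^+(\lambda)&=F\cup\{w\in\Omega\cap\overline{U'}:u(w)\ge\lambda\},\\
E^-(\lambda)&=F\cup\{w\in\Omega\cap\overline{U'}:u(w)\le\lambda\}.
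\end{align*}
If $p\in G(1/4,t)$, then with probability at least $3/4$ the process leaves $D(p,t)$ at time $\tau(p,t)$ and at a point of $U$. Hence $\lambda(p,t)>0$ and
\begin{equation}\label{eq:median}
\PP_p\big(Z_{\tau(p,t)}\in E^\pm(\lambda(p,t))\big)\ge1/4 .
\end{equation}

\begin{lemma}\label{lem:median}
Let $a=1/(4H(1/4))$, $\eta_0=a/8$ and $K_3=2K+1$. If $p,p'\in G(\eta_0,K_3t)$, $d(p,p')\le t$ and $s,s'\in[t/2,t]$, then $\lambda(p',s')\ge a\lambda(p,s)/2$.
\end{lemma}

\begin{proof}
Let $\lambda=\lambda(p,s)$ and $B=B(p',K_3t)$. Let $w\in\overline{D(p',s')}$. By \eqref{eq:median} and \eqref{eq:hit} with $r=2t$, the process from $w$ enters $E^+(\lambda)$ by time $\tau_B$ with probability at least $a$. If $q_B(w)\le a/2$, then with probability at least $a/2$ it does so without meeting $F$. In that case $u(w)\ge a\lambda/2$. By Markov's inequality, $w=Z_{\tau_{D(p',s')}}$ satisfies $q_B(w)\le a/2$ with $\PP_{p'}$-probability at least $1-2\eta_0/a=3/4$.
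\end{proof}

Put $\mu(x,t)=\lambda\big(p(x,t),t/(CK_3)\big)$. By doubling, the curve that joins $p(x,t)$ to $p(x',t')$ contains a chain between its endpoints with a bounded number of steps, each of length at most $t/(CK_3)$. By Lemma \ref{lem:median}, $\mu(x,t)$ and $\mu(x',t')$ are comparable. Normalize $u$ so that $\mu_0:=\mu(x_0,4r)=1$. Passing from $(x_0,4r)$ to $(x,4r)$ and then halving the scale repeatedly, we find $C_1,\beta\ge1$ such that
\begin{equation}\label{eq:poly}
C_1^{-1}(t/r)^\beta\le\mu(x,t)\le C_1(r/t)^\beta,\qquad x\in D(x_0,4r),\ t\le4r .
\end{equation}
For the same $x$ and $t$, \eqref{eq:median} and \eqref{eq:hit} give a constant $b\in(0,1)$ with
\begin{equation}\label{eq:thick}
\PP_x\big(T_{E^\pm(\mu(x,t))}\le\tau(x,Kt)\big)\ge b .
\end{equation}

\emph{Upper bound.} Let $m(s)=\sup_{D(x_0,s)}u$. Stop the process from $x\in D(x_0,s)$ when it enters $E^-(\mu(x,t))$ or leaves $B(x,Kt)$. By \eqref{eq:poly} and \eqref{eq:thick},
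\[
m(s)\le C_1(r/t)^\beta+(1-b)\,m(s+2Kt),\qquad s,t\le4r .
\]
Choose $\nu\in(0,1)$ with $(1-b)\nu^{-\beta}<1$. Iterate this inequality along $s_j=(4-\nu^j)r$, $j\ge0$, with $2Kt=s_{j+1}-s_j$. Since $u$ is bounded, we get
\[
m(3r)\le C_1\Big(\frac{2K}{1-\nu}\Big)^\beta\sum_{j\ge0}(1-b)^j\nu^{-j\beta}=:C_2 .
\]
Stopping at the exit time from $D(x_0,2r)$ gives $u\le C_2\omega$ on $D(x_0,2r)$.

\emph{Lower bound.} This is the box argument. Let $r_j=(1+1/j)r$ and $t_j=(C_12^{-j})^{1/\beta}r$, and let $j_0\ge1$ be the first index with $t_{j_0}\le r$. For $j\ge j_0$, \eqref{eq:poly} gives $\mu(x,t_j)\ge2^{-j}$. Set
\[
d_j=\sup\{\omega(x)/u(x):x\in D(x_0,r_j),\ u(x)\ge2^{-j}\},
\]
with $\sup\emptyset=0$. Then $d_{j_0}\le2^{j_0}$.

Let $x\in D(x_0,r_{j+1})$ with $2^{-j-1}\le u(x)<2^{-j}$. Let $\sigma$ be the exit time from $D(x_0,r_j)\cap\{u<2^{-j}\}$. Then $\omega(Z_\sigma)\le d_ju(Z_\sigma)$ unless $d(x_0,Z_\sigma)=r_j$. In that case the process has made
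\[
n_j=\lfloor(r_j-r_{j+1})/(Kt_j)\rfloor
\]
successive displacements of length $Kt_j$ without meeting $E^+(2^{-j})$. By \eqref{eq:thick} this has probability at most $(1-b)^{n_j}$. Therefore $\omega(x)\le d_ju(x)+(1-b)^{n_j}$, and
\[
d_{j+1}\le d_j+2^{j+1}(1-b)^{n_j}.
\]
Since $n_j$ grows like $2^{j/\beta}/j^2$, the $d_j$ are bounded by a constant $C_3$. Thus $\omega\le C_3u$ on $D(x_0,r)$.\qed

\subsection{Proof of Proposition \ref{prop:C}}\label{ssec:nec}

Let $U=D(x_0,C_*r/2)$ and $u(y)=\PP_y(\tau_U<T)$. Then $u\in\HH(U)$. The set $D(x_0,C_*r)$ contains points outside $\bar B(x_0,C_*r/2)$, so $u>0$ on $U$ by irreducibility. No constant below depends on $C_*$. All the subsets of $\Omega$ that we use lie in $D(x_0,C'r)$ for such a constant $C'$. Thus they lie in $U$ once $C_*$ is large, and the hypothesis applies to them.

The plan is as follows. The boundary Harnack principle limits the growth of $u$ away from a point where survival is likely. Limited growth produces such a point at twice the scale. Starting from the scale $\delta(x)$, we can then climb to any scale.

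Set
\[
a=\frac1{2H(1/(3A\Lambda_{1/4}))},\qquad\eta_1=\frac a2,\qquad K_4=3A(K+1),\qquad A_1=\frac{2A}a .
\]
Given $w>0$ and $p\in G(\eta_1,K_4w)$, define
\[
t(y)=\frac{\max\{d_*(p,y),2w\}}{2A},\qquad V_0=B_*(p,3w),\qquad V_{k+1}=\bigcup_{y\in V_k}B_*(y,t(y)).
\]
The sets $V_k$ are open and increasing, and $V_k\subset B_*(p,3\cdot2^kw)$. Moreover,
\begin{equation}\label{eq:sep}
d_*(V_k,\Omega\setminus V_{k+1})\ge w/A,\qquad\text{so}\qquad\Omega\cap\overline{V_k}\subset V_{k+1}.
\end{equation}
We will only need values of $k$ that are bounded by a constant.

\begin{lemma}\label{lem:growth}
We have $m_k:=\sup_{V_k}u\le A_1^{k+1}u(p)$.
\end{lemma}

\begin{proof}
Let $P=\{y\in\Omega:d_*(p,y)\le w\}$ and $v(y)=\PP_y(T_P<\tau_U)$. Then $v\in\HH(U\setminus P)$ and $v\le1$. It suffices to show that
\begin{equation}\label{eq:ratio}
\frac vu\ge\frac a{2A^{k+1}u(p)}\qquad\text{on }V_k .
\end{equation}
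Let $\sigma$ be the exit time from $B_*(p,3Aw)$ and $\psi(y)=\EE_yv(Z_\sigma)$. Then $\psi\le v$ and $\psi\in\HH(B_*(p,3Aw))$. By \eqref{eq:tame} and $\eta_1\le1/4$,
\[
\PP_p\big(Z_{\tau(p,w/\Lambda_{1/4})}\in P\big)\ge1/2 .
\]
Apply \eqref{eq:hit} to the closed set $P\cup F$ at the point $Z_\sigma\in\bar B(p,3Aw)$. The process from $p$ meets $P\cup F$ during $[\sigma,\tau(p,K_4w)]$ with probability at least $a$. It meets $F$ by time $\tau(p,K_4w)$ with probability at most $\eta_1$. Hence $\psi(p)\ge a/2$. Now $\mathrm{BHP}(p,3w;A)$, applied to $\psi$ and $u$, gives \eqref{eq:ratio} for $k=0$.

Assume \eqref{eq:ratio} for $k$, and let $y\in V_k$. If $d_*(p,y)<2w$, then $B_*(y,t(y))\subset V_0$. Otherwise $B_*(y,At(y))$ misses $P$. Then $\mathrm{BHP}(y,t(y);A)$ gives $v/u\ge v(y)/(Au(y))$ on $B_*(y,t(y))$. This proves \eqref{eq:ratio} for $k+1$.
\end{proof}

\begin{lemma}\label{lem:cork}
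For each $\eta'\in(0,1)$ there is $c=c(A,\eta')>0$ such that $B_*(x,t)$ meets $G(\eta',ct)$ for all $x$ and $t$ in the range considered.
\end{lemma}

\begin{proof}
We first find $C_4=C_4(A)$ such that
\begin{equation}\label{eq:climb}
p\in G(\eta_1,K_4w)\quad\Longrightarrow\quad B_*(p,C_4w)\cap G(\eta_1,2K_4w)\ne\emptyset .
\end{equation}
Let $n\ge1$. By Lemma \ref{lem:growth}, $m_{n+1}/m_1\le A_1^{n+2}$. Hence
\[
m_{k+1}\le A_1^6m_k
\]
for all but at most $(n+2)/6\le n/2$ indices $k\in\{1,\dots,n\}$. So it holds on a set $J$ of at least $n/4$ indices of the same parity.

By \eqref{eq:sep}, the process leaves $V_{k-1}$ at a point of $F\cup(V_k\setminus V_{k-1})$. Thus $m_k$ is also the supremum of $u$ on $V_k\setminus V_{k-1}$. For $k\in J$ choose $y_k\in V_k\setminus V_{k-1}$ with $u(y_k)\ge m_k/2$. By \eqref{eq:sep}, these points are $(w/A)$-separated.

Let $\sigma_k$ be the exit time from $B_*(y_k,t(y_k)/2)$. Then $u(y_k)\le m_{k+1}\PP_{y_k}(\sigma_k<T)$. So $\PP_{y_k}(\sigma_k<T)\ge2\theta$, where $\theta=A_1^{-6}/4$. Put $t_k=t(y_k)/(2\Lambda_\theta)$. By \eqref{eq:tame}, the event $\tau(y_k,t_k)<\sigma_k<T$ has probability at least $\theta$. Thus
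\[
y_k\in G(1-\theta,t_k),\qquad t_k\ge\frac{\max\{d(p,y_k),2w\}}{4A\Lambda_\theta}.
\]
By Lemma \ref{lem:count}(i), $B_*(y_k,t_k)$ meets $G(\eta_1,c't_k)$, where $c'$ does not depend on $n$. Let $M=8A\Lambda_\theta K_4/c'$. By Lemma \ref{lem:count}(ii) at scale $w/(2A\Lambda_\theta)$, the number of $y_k$ in $B(p,Mw)$ is bounded independently of $n$. So for a suitable $n=n(A)$, some $y_k$ satisfies $d(p,y_k)\ge Mw$. For this index $c't_k\ge2K_4w$ and $B_*(y_k,t_k)\subset V_{n+1}$. This proves \eqref{eq:climb}, with $C_4=3\cdot2^{n+1}$.

Given $x$ and $t$, let $w_0=2^{-j}t/C_4$ with $j$ so large that $K_4w_0<\delta(x)$. Then $x\in G(\eta_1,K_4w_0)$. Apply \eqref{eq:climb} with $w=w_0,2w_0,\dots,2^{j-1}w_0$ in turn. This gives a point of $B_*(x,t)\cap G(\eta_1,K_4t/C_4)$, and proves the lemma for $\eta'=\eta_1$. The general case follows from this one, applied to $B_*(x,t/2)$, and Lemma \ref{lem:count}(i).
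\end{proof}

\begin{lemma}\label{lem:doubling}
\begin{enumerate}
\item There is $C_5=C_5(A)\ge1$ such that $D(x,t)\subset B_*(x,C_5t)$.
\item For each $M\ge1$ there is $C(A,M)$ such that $\sup_{D(p,Mw)}u\le C(A,M)u(p)$ whenever $p\in G(\eta_1,K_4w)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Consider a $t$-separated subset of $D(x,Mt)$. By Lemma \ref{lem:cork}, we can move each of its points by a $d_*$-distance less than $t/4$ into $G(1/2,ct)$, where $c=c(A)\le1/2$. The new set is $(t/2)$-separated. By Lemma \ref{lem:count}(ii), its cardinality is bounded in terms of $A$ and $M$.

Since $D(x,t)$ is connected, (i) follows. For (ii), suppose that $D(p,Mw)\not\subset V_n$. Being connected, $D(p,Mw)$ meets $\Omega\cap\partial V_{k-1}\subset V_k\setminus V_{k-1}$ for every $1\le k\le n$. By \eqref{eq:sep}, it contains a $(w/A)$-separated set of at least $n/2$ points. Hence $D(p,Mw)\subset V_n$ for some $n=n(A,M)$, and Lemma \ref{lem:growth} applies.
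\end{proof}

We can now construct the reference points. Let $\eta'=\min\{\eta_1,c_0\eta\}$. By Lemma \ref{lem:cork}, there are $c\in(0,1/2)$ and points
\[
p(x,t)\in D(x,t)\cap G(\eta',2ct),\qquad\text{with }p(x,t)=x\text{ if }t<\delta(x).
\]
Let $p=p(x,t)$ and $p'=p(x',t')$, where $x'\in D(x,t)$ and $t/2\le t'\le t$. Both points lie in $D(x,2t)\cap G(\eta',ct)$. Put $A_2=AC_5$ and $m=\sup_{D(x,4A_2t)}u$. Lemma \ref{lem:doubling}(ii) gives a constant $C_6\ge1$ with
\[
m\le C_6\min\{u(p),u(p')\}.
\]
Let $\theta=1/((A+2)C_6)$ and
\[
O=\{y\in D(x,3A_2t):u(y)>\theta m\}.
\]
This open set contains $p$ and $p'$. For $y\in O$ we have $\theta m<u(y)\le(1-q(y,t/2))m$. Hence $O\subset G(1-\theta,t/2)$.

We claim that $p'$ lies in the component $V$ of $p$ in $O$. Let $\tau=\tau_{D(x,2A_2t)}$ and $v(y)=\EE_y[u(Z_\tau);Z_\tau\in V]$. For $y\in O$,
\[
\EE_y[u(Z_\tau);\tau_O\le\tau]=\EE_y[u(Z_{\tau_O});\tau_O\le\tau]\le\theta m .
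\]
So $v(p)\ge u(p)-\theta m$, and $v(p')\le\theta m$ if $p'\notin V$. By Lemma \ref{lem:doubling}(i), $\mathrm{BHP}(x,2C_5t;A)$ applies to $u$ and $v$ at $p$ and $p'$. If $p'\notin V$, it gives
\[
\frac{A+1}{A+2}=1-C_6\theta\le\frac{v(p)}{u(p)}\le A\frac{v(p')}{u(p')}\le AC_6\theta=\frac A{A+2},
\]
which is false.

Thus $p$ and $p'$ are joined by a curve in $G(1-\theta,ct)\cap B(x,3A_2t)$. Proposition \ref{prop:improve}, at scale $ct$, turns it into the required curve.\qed

\section{Euclidean domains}\label{sec:euclid}

\subsection{Proof of Theorem \ref{thm:euclid}}

Let $Z$ be the diffusion generated by $L$. In the next two lemmas, constants depend only on $n$ and the bounds on $a$.

\begin{lemma}\label{lem:tame}
For every domain $\Omega\subsetneq\R^n$, the metric $d_\Omega$ is tame.
\end{lemma}

\begin{proof}
Only \eqref{eq:tame} needs proof. Let $y\in\Omega$, $R=\Lambda t$ and $V=B_*(y,R)\cap B(y,t)$. Let $\phi\in C_c^\infty(\Omega)$ satisfy $0\le\phi\le1$ and vanish on $B_*(y,R/2)$. Then $g(x)=\EE_x\phi(Z_{\tau_V})$ is the weak solution in $V$ with $g-\phi\in W_0^{1,2}(V)$.

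We run De Giorgi's iteration on inner balls. Fix $h>0$ and put
\[
r_k=(1+2^{-k})\frac R4,\qquad h_k=(1-2^{-k})h,\qquad I_k=\frac1{h^2R^n}\int_{V\cap B_*(y,r_k)}(g-h_k)_+^2 .
\]
Since $|\nabla d_\Omega(y,\cdot)|\le1$ in $\Omega$, there is a function $0\le\chi\le1$ on $\Omega$ that equals $1$ on $B_*(y,r_{k+1})$, vanishes off $B_*(y,r_k)$, and satisfies $|\nabla\chi|\le2^{k+3}/R$. The function $f=\chi(g-h_{k+1})_+$ lies in $W_0^{1,2}(V)$. Caccioppoli's and Chebyshev's inequalities give
\[
\int|\nabla f|^2\le C4^kh^2R^{n-2}I_k,\qquad|\{f\ne0\}|\le4^{k+1}R^nI_k .
\]
The Faber--Krahn inequality $\int f^2\le C|\{f\ne0\}|^{2/n}\int|\nabla f|^2$ then gives $I_{k+1}\le C16^kI_k^{1+2/n}$. So $I_k\to0$ if $I_0$ is below a positive constant. As $V\subset B(y,t)$, we have $I_0\le Ch^{-2}\Lambda^{-n}$. It follows that $g(y)\le C\Lambda^{-n/2}$.

Let $\phi$ increase to $1$ on $\{x\in\Omega:d_\Omega(y,x)=R\}$. We conclude that the event in \eqref{eq:tame}, with $\Lambda$ in place of $\Lambda_\theta$, fails with probability at most $C\Lambda^{-n/2}$.
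\end{proof}

The following estimates are standard.

\begin{lemma}\label{lem:cap}
For $z\in\Omega$, $t>0$ and $0<\epsilon\le1/2$,
\[
\kappa(z,t)\le Cq(z,2t),\qquad\inf_{B(z,\epsilon t)}q(\cdot,t/2)\le C\epsilon^{-n/2}\kappa(z,t)^{1/2}.
\]
\end{lemma}

\begin{proof}
Let $E=\bar B(z,t)\setminus\Omega$ and $B=B(z,2t)$. The function $e(y)=\PP_y(T_E<\tau_B)$ is a version of the equilibrium potential of $E$ in $B$ for $L$. It lies in $W_0^{1,2}(B)$, and $-Le$ is a positive measure on $E$ of total mass $\int a\nabla e\cdot\nabla e$. This mass is comparable to $\Capa(E,B)$.

Test this measure against a cutoff function whose gradient is supported in the annulus $5t/4\le|y-z|\le7t/4$. Caccioppoli's and Harnack's inequalities there give
\[
\kappa(z,t)\le C\inf_{\partial B(z,3t/2)}e\le Ce(z)\le Cq(z,2t).
\]
On the other hand, Poincar\'e's inequality gives $\int e^2\le Ct^n\kappa(z,t)$, and $q(\cdot,t/2)\le e$ on $B(z,t/2)$. The second estimate follows.
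\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:euclid}]
By Theorem \ref{thm:main} and Lemma \ref{lem:tame}, each of (i) and (ii) is equivalent to conditions (b) and (c) of Theorem \ref{thm:main}. The first estimate of Lemma \ref{lem:cap} shows that (c) implies (iv). Clearly (iv) implies (iii). We show that (iii) implies (b).

Let $\gamma$ be as in (iii). We may assume that it meets $x$ and $y$ only at its ends. For the other points $z\in\gamma$ put
\[
t(z)=C^{-1}\min\{|z-x|,|z-y|\},\qquad\ell(z)=t(z)/(4K_1).
\]
If $\eta_*$ is small enough, Lemma \ref{lem:cap} gives points
\[
p(z)\in B(z,\ell(z))\cap G(c_0/2,\,t(z)/2).
\]
On an initial arc of $\gamma$ inside $B(x,\delta(x)/3)$, and on a final arc inside $B(y,\delta(y)/3)$, we may take $p(z)=z$.

If $|z-z'|\le\ell(z)$, then $t(z)/2\le t(z')\le2t(z)$. So Lemma \ref{lem:link} joins $p(z)$ to $p(z')$ in $G(1/2,\ell(z))\cap B(z,t(z))$. Every point of this set is within $(C+1)t(z)$ of $\{x,y\}$. Keep the two end arcs of $\gamma$, and replace the rest by finitely many such curves. The result is a $(1/2,C')$-uniform curve, where $C'$ depends only on $C$ and $K_1$.

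The statement for the Euclidean metric follows from Remark \ref{rem}(iii).
\end{proof}

\subsection{When inner uniformity is necessary}

A domain satisfies the \emph{capacity density condition} if $\kappa(\xi,t)$ is bounded below by a positive constant for all $\xi\in\partial\Omega$ and all $t$ below some fixed radius. Bounded simply connected plane domains are examples.

\begin{corollary}\label{cor:inner}
Let $\Omega\subset\R^n$, $n\ge2$, be a bounded domain, and let $L$ be as in Theorem \ref{thm:euclid}.
\begin{enumerate}
\item Suppose that $\Omega$ satisfies the capacity density condition. Then the scale-invariant boundary Harnack principle for $L$ holds in the metric $\rho$, or $d_\Omega$, if and only if $\Omega$ is inner uniform.
\item In general, $\Omega$ is inner uniform if and only if the principle holds in the metric $\rho$ for every diffusion that satisfies Assumption \ref{as} with $Y=\R^n$.
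\end{enumerate}
\end{corollary}

\begin{proof}
Curves that satisfy \eqref{eq:classical} are $(\eta,2C)$-uniform for every diffusion and every $\eta$. So inner uniformity is sufficient in both cases.

Conversely, suppose that the principle holds for a diffusion such that
\begin{equation}\label{eq:CDC}
q(z,M\delta(z))\ge2\eta\qquad\text{whenever $\delta(z)$ is small,}
\end{equation}
where $M,\eta>0$ are constants. For small $t$ this gives $G(\eta,t)\subset\{\delta\ge t/M\}$. By Theorem \ref{thm:main}(c), there is $R>0$ such that \eqref{eq:classical} holds for all pairs with $\rho(x,y)<R$. Initial arcs of these curves lead from every point of $\Omega$ to a fixed set $\{\delta\ge c\}$. That set lies in a compact path connected subset of $\Omega$. Concatenating, we get \eqref{eq:classical} for the pairs with $\rho(x,y)\ge R$ as well.

In (i), \eqref{eq:CDC} follows from Lemma \ref{lem:cap}. For (ii) we construct a diffusion that satisfies \eqref{eq:CDC}. For $x\in\Omega$, let $\xi(x)$ be a Borel choice of a nearest point of $F$, and let $e(x)=(x-\xi(x))/\delta(x)$. Put $a=I+(2n-1)\,e\otimes e$ on $\Omega$ and $a=I$ on $F$. Let $Z$ be a diffusion for $\mathcal L=\sum a_{ij}\partial_i\partial_j$, as in Examples \ref{ex}(ii).

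The function $\delta^{1/2}=\min_{\xi\in F}|\cdot-\xi|^{1/2}$ is locally semiconcave in $\Omega$. It is touched from above at $x$ by $|\cdot-\xi(x)|^{1/2}$. Hence, almost everywhere in $\Omega$,
\[
\mathcal L\delta^{1/2}\le\Big(\frac{n-1}2-\frac{2n}4\Big)\delta^{-3/2}=-\frac12\delta^{-3/2}.
\]
Let $z\in\Omega$ and $t\ge\delta(z)$. On $\Omega\cap B(z,t)$ we have $\delta\le2t$. So the function
\[
\Phi(x)=\Big(\frac{\delta(x)}t\Big)^{1/2}+\frac{|x-z|^2}{36nt^2}
\]
satisfies $\mathcal L\Phi\le0$ almost everywhere on that set.

Apply It\^o's formula to mollifications of $\Phi$ on relatively compact open subsets of $\Omega\cap B(z,t)$. Their Hessians are uniformly bounded above there and converge almost everywhere. By Krylov's estimate \cite{Bas98}, $Z$ spends no time in Lebesgue null sets. Fatou's lemma and an exhaustion therefore give $\EE_z\Phi(Z_{T\wedge\tau(z,t)})\le\Phi(z)$. Thus
\[
1-q(z,t)\le36n\,(\delta(z)/t)^{1/2},
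\]
which implies \eqref{eq:CDC}.
\end{proof}

\end{document}
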